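# Two interaction orders force ultrametricity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Gaussian field on the unit ball of a Hilbert space with covariance $\xi(x\cdot y)$, where $\xi$ is a power series with nonnegative coefficients and $\xi(0)=0$. We prove that the Gibbs measure proportional to $e^{\beta X}d\mu$ becomes ultrametric as $\beta\to\infty$, uniformly over all reference measures $\mu$ and all dimensions, if and only if $\xi$ is not a monomial. Thus every $p$-spin model with at least two interaction orders is ultrametric, on any configuration space and without perturbation. It also follows that a competing particle system which is quasi-stationary under a single such evolution is hierarchical. This proves the ultrametricity conjecture of Arguin and Chatterjee with two evolutions in place of infinitely many. We also determine exactly when its second assertion, that the system is a mixture of Ruelle cascades, is true.

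## 1. Introduction

Ruzmaikina and Aizenman [RA] showed that quasi-stationarity under independent increments singles out mixtures of exponential Poisson processes. They asked whether quasi-stationarity under correlated increments singles out the hierarchical structure of the Ruelle probability cascades (RPCs) [Ru]. Behind this lies the question of why the Gibbs measures of spin glasses are ultrametric.

### 1.1 Setting

A *state* is a random probability measure $G$ on the unit ball of a separable Hilbert space. Given $G$, let $\sigma^1,\sigma^2,\dots$ be independent samples, with overlaps $R_{ll'}=\sigma^l\cdot\sigma^{l'}$. Write $G\simeq G'$ if the arrays $(R_{ll'})_{l\ne l'}$ have the same law. Equivalently, $G$ and $G'$ have the same law up to isometry [AC, Proposition 1.3]. Let
$$\xi(r)=\sum_{p\ge1}a_pr^p,\qquad a_p\ge0,\qquad 0<\xi(1)<\infty,\qquad \mathcal P=\{p:a_p>0\}.$$
Call $\xi$ *mixed* if $|\mathcal P|\ge2$. Put $R^*=|R|$ if $\xi$ is even, and $R^*=R$ otherwise.

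Let $X$ be an independent centered Gaussian field with covariance $\xi(x\cdot y)$. One step of the evolution is
$$\mathsf T_\xi G(dx)\propto e^{X(x)-\xi(|x|^2)/2}\,G(dx).$$
When $G$ is atomic, the logarithms of its weights are the positions of the competing particles. A state is *quasi-stationary* if $\mathsf T_\xi G\simeq G$. More generally, it is *ancient* if there are states $G_0\simeq G,G_{-1},G_{-2},\dots$ with $\mathsf T_\xi G_{-k-1}\simeq G_{-k}$ for all $k\geq 0$.

### 1.2 Previous results

Aizenman, Sims and Starr [ASS] conjectured that robust quasi-stationarity characterizes the RPCs. Arguin and Aizenman [AA] proved a version of this when the overlaps take finitely many values, using infinitely many evolutions.

Arguin and Chatterjee [AC, Conjecture 1] stated the general conjecture: a state that is quasi-stationary under $\xi=ar^p$, for all $a>0$, for $p=1$ and infinitely many other $p$, is ultrametric and is a mixture of RPCs.

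Panchenko [P1] proved that the full Ghirlanda–Guerra identities imply ultrametricity. Arguin [Ar] derived these identities for particle systems that are quasi-stationary and ergodic for every power $p$. In spin glasses the identities are usually obtained by perturbing the Hamiltonian, or for *generic* mixtures, which contain infinitely many powers [P2]. Recently, Aronow and Lopatto [AL] proved them, and hence ultrametricity and convergence to the Parisi RPC, for all unperturbed even mixtures with Ising spins. Their proof uses the Parisi formula and the cavity structure of the hypercube.

### 1.3 Results

**Theorem 1 (universal ultrametricity).** *Let $\xi$ be mixed and $\varepsilon>0$. There is $\beta_0=\beta_0(\xi,\varepsilon)$ with the following property. For every probability measure $\mu$ on the unit ball of any separable Hilbert space, and every $\beta\ge\beta_0$, the Gibbs measure $G\propto e^{\beta X}\mu$ satisfies*
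$$\mathbb E\,G^{\otimes3}\Big(R^*_{12}\ge\min(R^*_{13},R^*_{23})-\varepsilon,\quad R^*_{12}\ge-\varepsilon\Big)\ge1-\varepsilon .$$
*This statement is false for every monomial $\xi$.*

A mixed $p$-spin model with $N$ spins, at any fixed temperature, is the case $\beta=\mathrm{const}\cdot\sqrt N$. So Theorem 1 gives ultrametricity, without perturbation, for Ising mixtures with odd terms, for non-generic spherical mixtures, and for bounded soft or vector spins, with arbitrary external fields and constraints.

The measure $\mu$ may also be random and independent of $X$. Hence adding one mixed field, whose variance diverges arbitrarily slowly, makes any model ultrametric.

**Theorem 2 (structure of ancient states).** *Let $\xi$ be mixed, and let $G$ be ancient, for example quasi-stationary. Then almost surely*
$$R^*_{12}\ge\min(R^*_{13},R^*_{23})\ge0 .$$
*Moreover, there are random probability measures $\zeta_1,\zeta_2,\dots$ on $[0,1]$, exchangeable jointly with the overlaps, such that for all $n\ge1$*
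$$\mathrm{Law}\big(R^*_{1,n+1}\,\big|\,(R^*_{ll'},\zeta_l)_{l,l'\le n}\big)=\frac1n\Big(\zeta_1+\sum_{l=2}^n\delta_{R^*_{1l}}\Big).\tag{1.1}$$

These are the Ghirlanda–Guerra identities, with an order parameter that may depend on the replica.

**Theorem 3 (the Arguin–Chatterjee conjecture).** *Let $\mathcal Q\subset\mathbb N$ have at least two elements, including an odd one. Suppose that for each $p\in\mathcal Q$, the state $G$ is quasi-stationary under $a_pr^p$ for some $a_p>0$.*

*(a) The overlaps of $G$ are nonnegative and ultrametric.*

*(b) If $\sum_{p\in\mathcal Q}1/p=\infty$, then $G$ is a mixture of RPCs.*

*(c) If $\sum_{p\in\mathcal Q}1/p<\infty$, there is a state that is quasi-stationary under $ar^p$ for all $a>0$ and $p\in\mathcal Q$, but is not a mixture of RPCs.*

Part (b) is close to what [Ar] and [P1] give together. The main new results are Theorems 1 and 2. We obtain no rate for $\beta_0$, and we do not identify the overlap law with a Parisi measure. Pure models, whose even Ising case is treated in [AL], are outside the scope of Theorem 1.

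### 1.4 Idea of the proof

The proof of ultrametricity uses neither the Ghirlanda–Guerra identities nor a formula for the free energy. Following [RA] and [Ar], we study past increments.

Conditioned on finitely many present samples $A$, the remote past is, to leading order, Gaussian noise with a drift vector $u_A$ (Section 3). Two samples that look different from a third see imperfectly correlated fields, as in the chaos arguments of [BSZ]. We show that their drifts then add (Section 4). This produces many sets that look like a single point from outside, and Gallai's modular decomposition turns these sets into a tree (Section 5).

## 2. The remote past

In Sections 2–5 we fix a mixed $\xi$ and an ancient state. If $\xi$ is even, replace $x$ by $x\otimes x$ and $\xi(r)$ by $\xi(\sqrt r)$, which squares the overlaps. After finitely many such replacements, $\mathcal P$ contains an odd number. So we may assume $R^*=R$. Fix $q_1<q_2$ in $\mathcal P$, at least one of them odd.

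Write $\Phi(x)=(\sqrt{a_p}\,x^{\otimes p})_{p\ge1}$, so that $\Phi(x)\cdot\Phi(y)=\xi(x\cdot y)$. On the unit ball, $\Phi$ is injective, uniformly continuous, and weak-to-weak continuous. We represent $X(x)=W(\Phi(x))$ with $W$ a standard (isonormal) Gaussian field.

### 2.1 The trajectory

Run the evolution from $G_{-K}$ up to time $0$, with $W_k$ driving the step from $-k$ to $-k+1$. At each time draw an infinite i.i.d. sample. Record all inner products of samples, and the values of the $W_k$ on tensor products of samples. The laws of these arrays are consistent as $K$ increases, so Kolmogorov's theorem gives one array for all negative times.

From this array we recover the measures $G_{-k}$, as limits of empirical measures, in a common Hilbert space. They are mutually absolutely continuous. Let $S$ be their common support, $\bar S$ its weak closure, $H$ its closed linear span, and $\mathbf H=\bigoplus_{p\geq 1}H^{\otimes p}$. With $V_t=W_1+\dots+W_t$,
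$$G_0(U)=\frac{Z_t(V_t;U)}{Z_t(V_t;S)},\qquad Z_t(w;U)=\int_Ue^{w(\Phi(x))-t\xi(|x|^2)/2}\,G_{-t}(dx).$$

Let $\Sigma=\{\sigma^1,\sigma^2,\dots\}$ be the samples at time $0$. Samples with different labels count as different elements. The set $\Sigma$ is dense in $S$, even after finitely many elements are removed. The letters $A,B$ denote finite sets of samples with fixed labels, and we abbreviate $\{\rho,\sigma\}$ to $\rho\sigma$.

The Gram–Schmidt procedure applied to the samples at time $-t$ gives orthonormal bases of $H$ and $\mathbf H$, called *frame $t$*. Fields are identified with their coordinate sequences, and $h\in\mathbf H$ with the field $h'\mapsto h\cdot h'$.

Let $\mathcal F_t$ be generated by the part of the array up to time $-t$, including the $W_k$ with $k>t$. Given $\mathcal F_t$, the fields $W_t,\dots,W_1$ are independent and standard in frame $t$. Let $\mathcal F_t(A)$ be generated by $\mathcal F_t$ and the frame-$t$ coordinates of the points of $A$. These $\sigma$-fields, which we complete, decrease in $t$. The change of basis between frames $t$ and $t'\ge t$ is $\mathcal F_t$-measurable.

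### 2.2 Definable objects

A random vector, operator or closed set is called $\mathcal F_t(A)$-measurable if its expression in frame $t$ is. Borrowing a word from model theory, we call it *definable over $A$* if this holds for every $t$.

Let $E_t^A$ be coordinatewise conditional expectation given $\mathcal F_t(A)$, in frame $t$. These are decreasing orthogonal projections on square-integrable random vectors, so they converge strongly. Define the *drift* of $A$ by
$$u_A=\lim_{t\to\infty}E_t^A\,b_A,\qquad b_A=\sum_{\sigma\in A}\Phi(\sigma)-|A|\,m,\qquad m=\int\Phi\,dG_0 .\tag{2.1}$$
It is bounded and definable over $A$, and $u_\emptyset=0$.

Consider the positive operators on $H$ of trace at most $1$ that are definable over $A$. Among them there is one, $T_A$, whose closed range $H_A$ almost surely contains the range of any other. To find it, maximize $\mathbb E\int|Px|^2G_0(dx)$, where $P$ projects onto the closed range. If $T^{(k)}$ is a maximizing sequence, then $\sum_k2^{-k}T^{(k)}$ attains the maximum. Its range is maximal because $S$ spans $H$. By exchangeability, we may take $T_A$ to be given by the same symmetric rule for all $A$ of the same size.

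Let $P_A$ be the projection onto $H_A$, and let $\mathbf H_A=\bigoplus_pH_A^{\otimes p}$. Then
$$A\subset H_A,\qquad H_B\subset H_A\ \text{ for }B\subset A,\qquad u_A\in\mathbf H_A .$$
The last assertion holds because, for each tensor component $u$ of $u_A$, the partial traces of $u\otimes u$ onto one factor are definable trace-class operators.

**Lemma 4.** *Suppose an object is obtained from $\Sigma$ and $(u_A,T_A)_A$ by a Borel rule that commutes with isometries and is unchanged by every permutation of the labels fixing those of $B$. Then it is definable over $B$.*

*Proof.* Fix $t$ and condition on $\mathcal F_t(B)$ and $W_t,\dots,W_1$. In frame $t$, the object is an $\mathcal F_t(B)$-measurable, permutation-invariant function of the samples outside $B$, which are i.i.d. with law $G_0$.

Infinite i.i.d. samples from $G_0$ and from $G_{-t}$ can be coupled to be permutations of each other (compare [Ts]). Indeed, take a Poisson process of points $(x,s)$ with intensity $G_0(dx)\,ds$ on $S\times\mathbb R_+$. Order it first by $s$, and then by $s/f(x)$, where $f=dG_{-t}/dG_0$.

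So we may replace $G_0$ by $G_{-t}$ without changing the conditional law of the object. By the Hewitt–Savage law, the object then equals an $\mathcal F_t(B)$-measurable value almost surely. ∎

**Lemma 5.** *If a closed subset $Y$ of the unit ball is definable over $B$, then $P_BY$ lies in the weak closure of $Y$. In particular $P_B\bar S\subset\bar S$.*

*Proof.* Fix $\varepsilon>0$ and write $\delta(x)=x-P_Bx$. For $z\in H_B$, let $T(z)$ be the element of least Hilbert–Schmidt norm in the closed convex hull of
$$\{\delta(x)\otimes\delta(x):x\in Y,\ |P_Bx-z|<\varepsilon\},$$
with $T(z)=0$ if this set is empty.

Average $T(z)$ over the centered Gaussian measure with covariance $T_B$. The result is a positive operator of trace at most $1$, definable over $B$, with range orthogonal to $H_B$. It is therefore zero. Hence $T(z)=0$ for a dense set of $z\in H_B$.

Given $x\in Y$, choose such a $z$ within $\varepsilon$ of $P_Bx$. For any finite-rank projection $\Pi$ there is then $x'\in Y$ with $|P_Bx'-P_Bx|<2\varepsilon$ and $|\Pi\delta(x')|<\varepsilon$. ∎

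## 3. Properties of the drift

Write $o_P(t)$ for a term that, divided by $t$, tends to zero in probability. Let $g$ be an independent standard field, with expectation $\mathbb E_g$.

**Lemma 6.** *Let $\Psi_t$ be $\mathcal F_t(A)$-measurable random functions of the field. Suppose $|\Psi_t(w+h)-\Psi_t(w)|\le C|h|$ for $h\in\mathbf H$, with $C$ a constant. Then*
$$\Psi_t(V_t)=\mathbb E_g\Psi_t(\sqrt t\,g+tu_A)+o_P(t).$$

*Proof.* By Bayes' formula, the law of $W_k$ given $\mathcal F_k(A)$ has a density with respect to the standard Gaussian law proportional to
$$f(w)=\mathbb E_g\prod_{\sigma\in A}\frac{e^{(w+\sqrt{k-1}\,g)(\Phi(\sigma))}}{Z_k(w+\sqrt{k-1}\,g;S)} .$$
Differentiating gives $\nabla\log f(W_k)=\mathbb E[b_A\mid\mathcal F_k(A),W_k]$, in frame $k$. This conditioning $\sigma$-field is contained in $\mathcal F_{k-1}(A)$.

By the Gaussian logarithmic Sobolev inequality and Jensen's inequality, the expected relative entropy of this law with respect to $N(u_A,I)$ is at most
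$$\tfrac12\mathbb E|\nabla\log f(W_k)-u_A|^2\le\tfrac12\mathbb E|E^A_{k-1}b_A-u_A|^2\xrightarrow[k\to\infty]{}0 .$$

For $k\le t$, the $\sigma$-field $\mathcal F_k(A)$ contains $\mathcal F_t(A)$ and $W_t,\dots,W_{k+1}$. By the chain rule and convexity of relative entropy, the law of $(W_t,\dots,W_1)$ given $\mathcal F_t(A)$ therefore has expected relative entropy $D_t=o(t)$ with respect to $N(u_A,I)^{\otimes t}$.

Under the latter law, Gaussian concentration bounds the probability that $\Psi_t(V_t)$ deviates from its mean by $\varepsilon t$ by $2e^{-ct}$, where $c=\varepsilon^2/2C^2$. By the entropy inequality, the true probability of this event is at most $(D_t+\log2)/(ct-\log2)$ for large $t$. This tends to zero. ∎

**Proposition 7.** *Let $B\subset A$ and $d=u_A-u_B$. Almost surely the following hold.*

*(a) $d\perp\mathbf H_B$.*

*(b) $d\cdot\Phi(x)\ge0$ for all $x\in\bar S$.*

*(c) If $A=B\cup\{\sigma\}$, then $d=\Phi(\sigma)-\int\Phi\,d\pi$ for some probability measure $\pi$ on $\{x\in\bar S\cap H_A:P_Bx=P_B\sigma\}$.*

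*Proof.* (a) Let $h_t$ be uniformly bounded $\mathcal F_t(B)$-measurable vectors. Apply Lemma 6 to $w\mapsto w(h_t)$, once over $A$ and once over $B$. This gives $d\cdot h_t\to0$ in probability.

Let $\lambda_i$ be the eigenvalues of $T_B$, with $\mathcal F_t(B)$-measurable eigenvectors $e_i^t$. If $d_p$ is the $p$-th component of $d$, then
$$d_p\cdot T_B^{\otimes p}d_p=\sum_{i_1,\dots,i_p}\lambda_{i_1}\cdots\lambda_{i_p}\,\big(d\cdot(e^t_{i_1}\otimes\dots\otimes e^t_{i_p})\big)^2 .$$
The right side tends to zero in $L^1$ by dominated convergence, and the left side does not depend on $t$. So it vanishes, which proves (a).

(b) The set $U=\{x\in S:d\cdot\Phi(x)<-\varepsilon\}$ is relatively open and $\mathcal F_t(A)$-measurable for every $t$. On the event $U\ne\emptyset$ we have $G_0(U)>0$. On this event, Lemma 6 over $A$ and then over $B$ gives
$$\begin{aligned}\log Z_t(V_t;S)&=\log Z_t(V_t;U)+o_P(t)\\
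&=\mathbb E_g\log Z_t(\sqrt t\,g+tu_A;U)+o_P(t)\\
&\le\mathbb E_g\log Z_t(\sqrt t\,g+tu_B;S)-\varepsilon t+o_P(t)\\
&=\log Z_t(V_t;S)-\varepsilon t+o_P(t).\end{aligned}$$
Hence $U=\emptyset$ almost surely, for every $\varepsilon>0$. Weak continuity extends the inequality to $\bar S$.

(c) Fix $\varepsilon>0$. Let $\mathcal C_\varepsilon$ be the closed convex hull of $\{\Phi(x):x\in S,\ |T_B(x-\sigma)|<\varepsilon\}$. Write the point of $\mathcal C_\varepsilon$ nearest to $\Phi(\sigma)-d$ as $\Phi(\sigma)-d+h$. We show that $h=0$.

The vector $h$ is definable over $A$ and bounded by a constant $C$. So $h=h_t(\sigma)$ for an $\mathcal F_t(B)$-measurable random function $h_t$ with $|h_t|\le C$. Put
$$c_t(x)=\sup\big\{h_t(x)\cdot(\Phi(x)-\Phi(x')):x'\in S,\ |T_B(x-x')|<\varepsilon\big\},$$
$$Y_t(w,x)=w(h_t(x))-t\,u_B\cdot h_t(x)-t\,c_t(x).$$
The nearest-point property gives $d\cdot h\ge c_t(\sigma)+|h|^2$. By Lemma 6 over $A$,
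$$Y_t(V_t,\sigma)\ge t|h|^2+o_P(t).\tag{3.1}$$

Partition $S$, in an $\mathcal F_t(B)$-measurable way, into cells on which $|T_B(x-x')|<\varepsilon$. Since $\operatorname{tr}T_B\le1$, the number of cells can be bounded in terms of $\varepsilon$ alone. For a cell $U$ of positive measure and $s\ge0$, let
$$\Psi^s_t(w)=\log\int_Ue^{w(\Phi(x))-t\xi(|x|^2)/2+sY_t(w,x)}\,G_{-t}(dx).$$
Let $\langle\cdot\rangle$ average over independent $x,x'$ from the corresponding Gibbs measure on $U$. Gaussian integration by parts gives
$$\begin{aligned}&\frac d{ds}\,\mathbb E_g\Psi_t^s(\sqrt t\,g+tu_B)\\
&\qquad=t\,\mathbb E_g\big\langle h_t(x)\cdot[\Phi(x)-\Phi(x')+sh_t(x)-sh_t(x')]-c_t(x)\big\rangle\le2sC^2t .\end{aligned}$$
By Lemma 6 over $B$, we get $\Psi_t^s(V_t)-\Psi^0_t(V_t)\le s^2C^2t+o_P(t)$. Summing over the cells,
$$\int e^{sY_t(V_t,x)}G_0(dx)\le e^{s^2C^2t+o_P(t)} .$$
Given $\mathcal F_t(B)$ and $V_t$, the sample $\sigma$ has law $G_0$. Markov's inequality therefore gives $Y_t(V_t,\sigma)\le sC^2t+o_P(t)$ for every $s>0$. Comparing with (3.1) shows that $h=0$.

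Thus $\Phi(\sigma)-d=\int\Phi\,d\pi_\varepsilon$ for a probability measure $\pi_\varepsilon$ on the weakly compact set $\{x\in\bar S:|T_B(x-\sigma)|\le\varepsilon\}$. A limit point as $\varepsilon\to0$ is carried by $\{x\in\bar S:P_Bx=P_B\sigma\}$. Since $\Phi(\sigma)-d\in\mathbf H_A$, we may replace it by its image under $P_A$, using Lemma 5. ∎

**Lemma 8.** *Let $\Pi$ be an orthogonal projection on $\mathbf H$ that is definable over $\emptyset$. If $u_\sigma\cdot\Pi\Phi(\sigma)=0$ almost surely, then $\Pi\Phi$ is almost surely constant on $\bar S$.*

*Proof.* The vector $\Pi\Phi(\sigma)$ is definable over $\sigma$. So by (2.1),
$$0=\mathbb E\big[(\Phi(\sigma)-m)\cdot\Pi\Phi(\sigma)\big]=\mathbb E\int|\Pi(\Phi(x)-m)|^2\,G_0(dx).\qquad∎$$

For $x\in\bar S$, define a function on $\Sigma$ by
$$F_x(\sigma)=u_\sigma\cdot\Phi(x).$$
By Proposition 7(b), $F_x\ge0$. By parts (a) and (b),
$$x\in\bar S\cap H_\rho\quad\Longrightarrow\quad F_x(\sigma)\le u_{\rho\sigma}\cdot\Phi(x)=F_x(\rho)\ \text{ for all }\sigma\in\Sigma.\tag{3.2}$$
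The orthogonal complement of $\{u_\sigma:\sigma\in\Sigma\}$ is definable over $\emptyset$, by Lemma 4. Lemma 8 applied to it shows that, for finitely many $x_i\in\bar S$,
$$\sum_ic_i=0\ \text{ and }\ \sum_ic_iF_{x_i}\equiv0\quad\Longrightarrow\quad\sum_ic_i\Phi(x_i)=0 .\tag{3.3}$$

## 4. A three-point property

**Proposition 9.** *Almost surely, for all $\rho,\sigma\in\Sigma$ and $x\in\bar S$,*
$$F_x(\sigma)>F_x(\rho)\quad\Longrightarrow\quad P_\rho\sigma=P_\rho x .$$

*Proof.* The hypothesis is weakly open in $x$ and the conclusion is weakly closed. So we may take $x=\tau\in\Sigma$, with $\rho,\sigma,\tau$ distinct. We work on the event where the conclusions of Sections 2 and 3 hold for all finite sets of samples.

**Step 1: an inequality for drifts.** Put
$$d_\sigma=u_{\rho\sigma}-u_\rho,\quad d'_\sigma=u_{\rho\sigma\tau}-u_{\rho\tau},\quad d_\tau=u_{\rho\tau}-u_\rho,\quad d'_\tau=u_{\rho\sigma\tau}-u_{\rho\sigma}.$$
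Let $\pi_\sigma,\pi'_\sigma,\pi_\tau,\pi'_\tau$ be the corresponding measures from Proposition 7(c). The failure of the drifts to add is measured by
$$J=d_\sigma-d'_\sigma=d_\tau-d'_\tau=\int\Phi\,d(\pi'_\sigma-\pi_\sigma)=\int\Phi\,d(\pi'_\tau-\pi_\tau).\tag{4.1}$$

By Proposition 7(a), $d'_\sigma\perp\mathbf H_{\rho\tau}$ and $d'_\tau\perp\mathbf H_{\rho\sigma}$. Hence $|J|^2=d_\sigma\cdot d_\tau+d'_\sigma\cdot d'_\tau$. By parts (b) and (c), $d'_\sigma\cdot d'_\tau\le\Phi(\sigma)\cdot d'_\tau=0$. The same two parts bound $d_\sigma\cdot d_\tau$, and we obtain
$$|J|^2\le d_\sigma\cdot d_\tau\le\Phi(\sigma)\cdot d_\tau .\tag{4.2}$$
Also $J\cdot\Phi(\tau)=d_\sigma\cdot\Phi(\tau)\ge F_\tau(\sigma)-F_\tau(\rho)$. It is therefore enough to show that $J\ne0$ implies $P_\rho\sigma=P_\rho\tau$.

**Step 2: comparing one coordinate.** Fix a unit vector $e\in H_\rho$ and write $\theta_x=e\cdot x$. We claim:

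*If $\theta_\sigma\ne\theta_\tau$, then $J=0$, unless $\xi$ is odd and $\theta_\sigma=-\theta_\tau$.*

By symmetry, assume $\theta_\tau\ne0$. The measures $\pi_\sigma,\pi'_\sigma$ are carried by $\{\theta_x=\theta_\sigma\}$, and $\pi_\tau,\pi'_\tau$ by $\{\theta_x=\theta_\tau\}$. Write $q=q_2\ge2$. Since $d'_\tau\perp\mathbf H_{\rho\sigma}$, for $j=1,2$ we have
$$J\cdot(e^{\otimes(q-j)}\otimes\sigma^{\otimes j})=\sqrt{a_q}\,\theta_\tau^{\,q-j}\Big((\sigma\cdot\tau)^j-\int(\sigma\cdot x)^j\,\pi_\tau(dx)\Big).\tag{4.3}$$
Define the quadratic form
$$Q(z)=\int\big(z\cdot(x-\tau)\big)^2\,\pi_\tau(dx).$$
If $Q(\sigma)=0$, then $\Phi(\sigma)\cdot d_\tau=0$, and (4.2) gives $J=0$. To prove $Q(\sigma)=0$, let $\kappa(\theta)=(\theta^{p-1})_{p\in\mathcal P}$ and distinguish two cases.

*Case 1: $\kappa(\theta_\sigma)=0$.* Then $\theta_\sigma=0$ and $1\notin\mathcal P$, so $q\ge3$. By (4.1), the left side of (4.3) vanishes for $j=1,2$. Hence $Q(\sigma)=0$.

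*Case 2: $\kappa(\theta_\sigma)\ne0$.* Since $\xi$ is mixed and not even, and we are outside the stated exception, $\kappa(\theta_\sigma)$ and $\kappa(\theta_\tau)$ are linearly independent. Keep $\rho,\tau,e,\pi_\tau$ fixed. Let $\mathcal E$ be the set of all $\sigma\in\Sigma\setminus\{\rho,\tau\}$ with this independence property. We show that $Q=0$ on $\mathcal E$.

Let $\sigma\in\mathcal E$ and $z\in H$. By (4.1), the sequence
$$\big(a_p^{-1/2}J\cdot(e^{\otimes(p-1)}\otimes z)\big)_{p\in\mathcal P}$$
is a multiple of both $\kappa(\theta_\sigma)$ and $\kappa(\theta_\tau)$. So it is zero. Taking $z=\sigma$ shows that both sides of (4.3) vanish for $j=1$. The case $j=2$ then gives
$$\sqrt{a_q}\,|\theta_\tau|^{q-2}\,Q(\sigma)\le|J|.\tag{4.4}$$
Taking instead $z\in H_{\rho\tau}$, and using $d'_\sigma\perp\mathbf H_{\rho\tau}$, gives
$$\int Px\,\pi_\sigma(dx)=P\sigma,\qquad\text{where }P=P_{\rho\tau}.\tag{4.5}$$

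For $\eta>0$, let $Q_\eta(z)=Q(z)+\eta|Pz|^2$. This is a nonnegative quadratic form in $Pz$, so it is weakly lower semicontinuous. Choose $\sigma=\sigma_\eta\in\mathcal E$ with $Q_\eta(\sigma)\ge\sup_{\mathcal E}Q_\eta-\eta^2$.

The condition defining $\mathcal E$ is open in $\theta$, so $\pi_\sigma$ is carried by the weak closure of $\mathcal E$. Thus $\int Q_\eta\,d\pi_\sigma\le\sup_{\mathcal E}Q_\eta$. By (4.5),
$$\int Q_\eta(x-\sigma)\,\pi_\sigma(dx)=\int Q_\eta\,d\pi_\sigma-Q_\eta(\sigma)\le\eta^2 .$$
In particular $\int|Px-P\sigma|^2\,\pi_\sigma(dx)\le\eta$. By (4.2) and uniform continuity of $\Phi$,
$$|J|^2\le d_\tau\cdot\int\big(\Phi(P\sigma)-\Phi(Px)\big)\,\pi_\sigma(dx)\longrightarrow0\qquad(\eta\to0).$$
Now (4.4) gives $Q(\sigma_\eta)\to0$. Since $\sup_{\mathcal E}Q\le Q(\sigma_\eta)+\eta+\eta^2$, the claim follows.

**Step 3: signs.** Suppose $J\ne0$. A vector space is not the union of two proper subspaces. So Step 2 shows that either $P_\rho\sigma=P_\rho\tau$, or $\xi$ is odd and $P_\rho\sigma=-P_\rho\tau=:y$.

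In the second case $\pm y\in\bar S$ by Lemma 5. The functions $F_y$ and $F_{-y}=-F_y$ are both nonnegative, so both vanish. By (3.3), $\Phi(y)=\Phi(-y)$, and so $y=0$. ∎

## 5. Proof of Theorem 2

### 5.1 Modules

A nonempty set $M\subset\Sigma$ is a *module* if, for each $\rho\notin M$, the overlap $\rho\cdot\sigma$ is the same for all $\sigma\in M$. By Proposition 9,
$$\text{every nonempty set }\{\sigma\in\Sigma:F_x(\sigma)\ge s\},\ x\in\bar S,\text{ is a module.}\tag{5.1}$$

Two sets *cross* if they intersect and neither contains the other. A module is *strong* if it crosses no module. For $\sigma\ne\tau$, let $\alpha(\sigma,\tau)$ be the least strong module containing both. We call these sets *nodes*. The nodes containing a given point form a chain.

We use Gallai's decomposition theorem for infinite symmetric edge-colourings, the colour here being the overlap ([HR]; see also [HPW, §6]).

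> The maximal strong modules properly contained in a node $\alpha$, called its *children*, partition $\alpha$. Either $\alpha$ is *constant*, meaning that all pairs of points in different children have the same overlap, or $\alpha$ is *prime*, meaning that it has at least three children and every module meeting two of them contains $\alpha$.

These notions are Borel, so Lemma 4 applies to them. Indeed, the least module containing a pair is obtained by repeatedly adding the points that distinguish two points already present. The node $\alpha(\sigma,\tau)$ is obtained from it by repeatedly adding all pair-generated modules that cross the current set. In both cases one takes the union of a sequence of stages.

For a module $M$, let $L_M$ be the closed span of $M-M$, and let $y_M$ be the point of least norm in the closed affine hull of $M$. Points outside $M$ are orthogonal to $L_M$, and $y_M\cdot\sigma=|y_M|^2$ for $\sigma\in M$. The norm $|y_M|$ can only decrease as $M$ grows.

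Call a node $\alpha$ *good* if $\sigma\cdot\tau=|y_\alpha|^2$ whenever $\sigma,\tau$ lie in different children, and *bad* otherwise. We will show that there are no bad nodes. We begin with two observations.

**(i) A constant node with infinitely many children is good.** Let $a$ be the common overlap, and let $y$ be a weak limit of points from distinct children. Then $y\cdot\sigma=a$ for all $\sigma\in\alpha$. Hence $y=y_\alpha$ and $|y|^2=a$.

**(ii) If $y_\gamma=y_\alpha$ for some child $\gamma$, then $\alpha$ is good.** For $\sigma\in\gamma$ and $\tau\in\alpha\setminus\gamma$ we have $\sigma\cdot\tau=y_\gamma\cdot\tau=|y_\alpha|^2$. So $\alpha\setminus\gamma$ is a module, and $\alpha$ is not prime. It is therefore constant, with overlap $|y_\alpha|^2$.

Let $\alpha$ be a bad node, let $\rho\in\alpha$, and let $\gamma$ be the child containing $\rho$. By (ii), the interval $(|y_\alpha|^2,|y_\gamma|^2)$ is nonempty. For fixed $\rho$, these intervals are disjoint for different nodes. Thus $\alpha$ is determined by $\rho$ and a rational number. There are only countably many rationals, so Lemma 4 gives:

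**(iii) A bad node, and objects built canonically from it and from a point $\rho$ in it, may be treated as definable over $\rho$.**

### 5.2 A prime node has finitely many children

Let $\alpha$ be prime, hence bad. Call a point $x$ of the weak closure of $\alpha$ *flat* if $F_x$ attains its maximum over $\Sigma$ at every point of $\alpha$. Denote this maximum by $s(x)$.

*There are finitely many flat points, and $s(x)$ determines $x$.* Fix $\sigma\in\Sigma$. One possibility is that $F_x(\sigma)=s(x)$ for all flat $x$. Otherwise $F_x(\sigma)<s(x)$ for some flat $x$. Then Proposition 9 shows that $P_\sigma$ is constant on $\alpha$, so $F_{x'}(\sigma)=u_\sigma\cdot\Phi(P_\sigma x')$ is the same for all flat $x'$.

In both cases, for flat points $x_i$, the relations $\sum c_i=\sum c_is(x_i)=0$ imply $\sum c_iF_{x_i}(\sigma)=0$. By (3.3), $\Phi(x)$ is an affine function of $s(x)$ on flat points. In particular, $s(x)$ determines $x$, and the vectors $\Phi(x)$ lie on a line.

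If there are two distinct flat points, choose $z\in H$ whose inner products with them differ. The linear map taking $\Phi(x)$ to $((z\cdot x)^{q_1},(z\cdot x)^{q_2})$ is then injective on that line. The curve $(\theta^{q_1},\theta^{q_2})$ meets a line of the plane in finitely many points. So there are finitely many flat points.

*If $\rho,\tau$ lie in different children, then $P_\rho\tau$ is flat and does not depend on $\rho$.* By (3.2), $F_\tau$ is maximal at $\tau$. By (5.1) and primality, $F_\tau$ is therefore constant on the part of $\alpha$ outside the child of $\tau$.

Let $x=P_\rho\tau$, and let $\gamma$ be the child containing $\rho$. By (iii) and Lemma 5, $x$ is a weak limit of points $\tau_i\in\alpha\setminus\gamma$. There are at least three children, so along a subsequence the $\tau_i$ also avoid a second child $\gamma'$. For $\sigma\in\gamma'$ we have $F_{\tau_i}(\sigma)=F_{\tau_i}(\rho)$, and hence $F_x(\sigma)=F_x(\rho)$.

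By (3.2), $F_x$ is maximal at $\rho$. The module on which it is maximal meets $\gamma$ and $\gamma'$, so it contains $\alpha$. Thus $x$ is flat. Finally, $s(x)=F_x(\rho)=F_\tau(\rho)$ does not depend on $\rho$, so neither does $x$. Write $x=x(\tau)$.

Suppose that $\tau,\tau'$ lie in different children and $x(\tau)=x(\tau')$. Then $\rho\cdot\tau=\rho\cdot x(\tau)=\rho\cdot\tau'$ for $\rho$ in any third child. The union of the two children would be a module, contradicting primality. So there are no more children than flat points.

### 5.3 There are no bad nodes

By (i) and §5.2, a bad node $\alpha$ has finitely many children. Put
$$D_\alpha=\operatorname{span}\{y_\gamma-y_{\gamma'}:\gamma,\gamma'\text{ children of }\alpha\}\subset L_\alpha,\qquad \mathbf D_\alpha=D_\alpha^{\otimes q_1}\oplus D_\alpha^{\otimes q_2}.$$
The space $D_\alpha$ is orthogonal to every point outside $\alpha$, and to $L_\gamma$ for each child $\gamma$. Any two nodes are disjoint or nested, so the spaces $D_\alpha$ of different bad nodes are mutually orthogonal. For $h\in\mathbf D_\alpha$, the function $\sigma\mapsto h\cdot\Phi(\sigma)$ vanishes outside $\alpha$ and is constant on each child.

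By (iii), the average of $y_\gamma\otimes y_\gamma$ over the children is definable over each $\sigma\in\alpha$. Hence $D_\alpha\subset H_\sigma$. For $h\in\mathbf D_\alpha$ and $\sigma,\tau\in\alpha$, Proposition 7(a) now gives
$$u_\sigma\cdot h=u_{\sigma\tau}\cdot h=u_\tau\cdot h=:v_\alpha(h).$$
Let $\Pi$ project onto the orthogonal sum of the spaces $\ker v_\alpha\subset\mathbf D_\alpha$, over all bad nodes. It is definable over $\emptyset$. Only nodes containing $\sigma$ contribute to $\Pi\Phi(\sigma)$, so $u_\sigma\cdot\Pi\Phi(\sigma)=0$. By Lemma 8,
$$h\in\mathbf D_\alpha,\ v_\alpha(h)=0\quad\Longrightarrow\quad h\cdot\Phi\text{ is constant on }\Sigma.\tag{5.2}$$

Suppose a bad node $\alpha$ exists. The point of least norm in the affine hull of the $y_\gamma$ is orthogonal to $D_\alpha$ and to every $L_\gamma$, so it equals $y_\alpha$. The vectors $y_\gamma-y_\alpha\in D_\alpha$ are nonzero by (ii). They are not all equal, since their affine hull contains $0$. So there are children $\gamma,\gamma'$ and $z\in D_\alpha$ such that $\theta=z\cdot y_\gamma$ and $\theta'=z\cdot y_{\gamma'}$ are distinct and nonzero.

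Since $q_1\ne q_2$ and one of them is odd, $(\theta^{q_1},\theta^{q_2})$ and $(\theta'^{q_1},\theta'^{q_2})$ are not positive multiples of each other. Hence some linear combination $h$ of $z^{\otimes q_1}$ and $z^{\otimes q_2}$ has $h\cdot\Phi>0$ on $\gamma$ and $h\cdot\Phi<0$ on $\gamma'$.

The function $h\cdot\Phi$ takes finitely many values on $\Sigma$. So its maximum and minimum over $\bar S$ are both attained in $\alpha$. For $\sigma\in\alpha$, Proposition 7(c) with $B=\emptyset$ reads
$$v_\alpha(h)=h\cdot\Phi(\sigma)-\int h\cdot\Phi\,d\pi .$$
Taking $\sigma$ at the maximum and then at the minimum gives $v_\alpha(h)=0$. This contradicts (5.2).

### 5.4 Ultrametricity and the identities

All nodes are good, so $\sigma\cdot\tau=|y_{\alpha(\sigma,\tau)}|^2\ge0$. The nodes $\alpha(\sigma,\rho)$ and $\alpha(\tau,\rho)$ are nested, and the larger one contains $\alpha(\sigma,\tau)$. Therefore
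$$\sigma\cdot\tau\ge\min(\sigma\cdot\rho,\ \tau\cdot\rho).$$

It remains to prove (1.1). Let $\sigma=\sigma^1$, and let $\Lambda$ be the closure of $\{\sigma\cdot x:x\in S\}$. If $r=\sigma\cdot\tau$ with $\tau\ne\sigma$, then $y=y_{\alpha(\sigma,\tau)}$ satisfies
$$y\cdot x=\min(\sigma\cdot x,\,r)\quad\text{for all }x\in S .$$
To check this, consider samples inside and outside $\alpha(\sigma,\tau)$. By weak compactness, such a vector $y_r\in H$ exists for every $r\in\Lambda$, and it is unique. So $y_r$ is definable over $\sigma$ whenever $r$ is. A countable dense set of such $r$ is obtained by taking, for each rational, the smallest nearest point of $\Lambda$.

Let $A=\{\sigma^1,\dots,\sigma^n\}$ and $\mathcal T(A)=\bigcap_t\mathcal F_t(A)$. Let $\zeta_l$ be the conditional law, given $\mathcal T(\sigma^l)$, of the overlap of $\sigma^l$ with a new sample. Consider the signed measure
$$n\,\mathrm{Law}\big(R_{1,n+1}\mid\mathcal T(A)\big)-\zeta_1-\sum_{l=2}^n\delta_{R_{1l}}$$
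on $\Lambda$, which has total mass zero.

Proposition 7(a) gives $(u_A-u_\sigma)\cdot y_r^{\otimes q_1}=0$. By (2.1), this says that the signed measure annihilates the function $\min(\cdot,r)^{q_1}$. These functions and the constants span a dense subspace of $C(\Lambda)$. So the signed measure is zero, which proves (1.1). ∎

## 6. Proofs of Theorems 1 and 3

We use two known facts. First, the set of laws of off-diagonal overlap arrays of states is weakly compact, by the Dovbysh–Sudakov representation [AC, Theorem 1.2]. Second, $\mathsf T_\xi$ acts continuously on this set [AC, Theorem 1.4].

### Proof of Theorem 1

Suppose the conclusion fails for some $\varepsilon$, along measures $\mu_k$ and $\beta_k\to\infty$. For integers $0\le j\le\beta_k^2$, put
$$G^{(k)}_{-j}(dx)\propto\exp\Big(\sqrt{\beta_k^2-j}\,X(x)+j\,\xi(|x|^2)/2\Big)\,\mu_k(dx).$$
Then $\mathsf T_\xi G^{(k)}_{-j-1}\simeq G^{(k)}_{-j}$. Along a diagonal subsequence, the overlap laws converge for every $j$. By continuity, the limit of $G_0^{(k)}$ is ancient. It gives probability at least $\varepsilon$ to the closed event
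$$\{R^*_{12}\le\min(R^*_{13},R^*_{23})-\varepsilon\}\cup\{R^*_{12}\le-\varepsilon\}.$$
This contradicts Theorem 2.

*Failure for monomials.* Let $\xi=ar^p$. Write $\mathrm{PP}(m)$ for the Poisson process on $(0,\infty)$ with intensity $mw^{-1-m}dw$. Multiplying its points by independent copies of $e^{N(0,v)}$ has the same effect in law as multiplying them all by $e^{mv/2}$. Set
$$m=\tfrac1{10},\qquad(\theta_1,m_1)=(\tfrac13,\tfrac35),\qquad(\theta_2,m_2)=(\tfrac23,\tfrac9{10}),\qquad c_k=\theta_k^{1/p}.$$
Take independent processes $(w_i)_i\sim\mathrm{PP}(m)$ and $(w_{ikj})_j\sim\mathrm{PP}(m_k)$, for $k=1,2$, and orthonormal vectors $e_i,f_{ikj}$. Let $G$ give weight proportional to $w_i^{\theta_k}w_{ikj}$ to the unit vector
$$x_{ikj}=c_ke_i+\sqrt{1-c_k^2}\,f_{ikj}.$$
The weights are summable because $m/\theta_k<m_k<1$.

We can write $X(x_{ikj})=\sqrt a\,\big(\theta_kg_i+\sqrt{1-\theta_k^2}\,g_{ikj}\big)$ with independent standard Gaussians. So, in law and up to relabelling, one step multiplies the weights of type $k$ by
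$$\exp\Big(\frac a2\big(\theta_km+(1-\theta_k^2)m_k\big)\Big)=\exp\Big(\frac a2\cdot\frac{17}{30}\Big)\qquad(k=1,2).$$
The factor is the same for both types, so $G$ is quasi-stationary.

Two points of type 1 and one of type 2, with the same $i$, have overlaps $c_1^2<c_1c_2=c_1c_2$. So $G$ is not ultrametric. Given $G$, the state $\mathsf T_\xi^tG\simeq G$ is the Gibbs measure with $\mu=G$ and $\beta^2=t$. Hence the conclusion of Theorem 1 fails for $\xi$. ∎

### Proof of Theorem 3

We use the following standard facts about cascades [Ru; P2, Chapter 2]. For each probability measure $\zeta$ on $[0,1]$, the RPC with overlap law $\zeta$ is quasi-stationary under every $\mathsf T_\xi$. Its array is the only exchangeable ultrametric overlap array that satisfies (1.1) with all $\zeta_l=\zeta$.

**(a)** We have $\mathsf T_\xi\mathsf T_{\xi'}G\simeq\mathsf T_{\xi+\xi'}G$. So $G$ is quasi-stationary under a mixed, non-even $\xi_0$, and Theorem 2 applies.

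**(b)** Fix $p\in\mathcal Q$, and let $\mathbb E_s$ refer to the state $\mathsf T_{sr^p}G$, for $0\le s\le a_p$. The evolutions commute, so this state is also quasi-stationary under $\xi_0$ and satisfies (1.1).

Write $K=R^p$ and $k_l=\int r^p\,\zeta_l(dr)$. By (1.1) and exchangeability,
$$\begin{aligned}2\,\mathbb E_sK_{12}K_{13}&=\mathbb E_sk_1^2+\mathbb E_sK_{12}^2,\\
3\,\mathbb E_sK_{12}K_{34}&=\mathbb E_sK_{12}k_3+2\,\mathbb E_sK_{12}K_{13},\\
2\,\mathbb E_sK_{12}k_3&=\mathbb E_sk_1k_2+\mathbb E_sk_1^2 .\end{aligned}$$
Gaussian integration by parts and these identities give
$$\frac d{ds}\mathbb E_sK_{12}=\mathbb E_s\big[K_{12}^2-4K_{12}K_{13}+3K_{12}K_{34}\big]=-\tfrac14\,\mathbb E_s(k_1-k_2)^2 .$$
This derivative is continuous and nonpositive. By quasi-stationarity, its integral over $[0,a_p]$ is zero. Hence $k_1=k_2$ almost surely at $s=0$.

This holds for all $p\in\mathcal Q$. By Müntz's theorem, all the $\zeta_l$ equal one random measure $\zeta$. Conditionally on $\zeta$, identity (1.1) shows that the array is that of the RPC with parameter $\zeta$.

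**(c)** We superpose two cascades that move at the same speed, an obstruction pointed out in [AA] for a single evolution.

By Müntz's theorem, some nonzero signed measure $\nu$ on $[0,1]$ annihilates $1$, $r$, and $r^{p+1}$ for all $p\in\mathcal Q$. Let $\nu^\pm$ be the normalized positive and negative parts of $r\,\nu(dr)$, and put $\zeta^\pm=\frac12(\delta_0+\nu^\pm)$. These two measures are distinct, give mass $\frac12$ to $0$, and have equal $p$-th moments for $p\in\mathcal Q$.

The RPC with parameter $\zeta^\pm$ is the normalization of $\sum_iw_iG_i$. Here $(w_i)\sim\mathrm{PP}(\frac12)$, and the $G_i$ are i.i.d. states in orthogonal subspaces, independent of the weights, with law $\lambda^\pm$ up to isometry. For any state of this form, the law of the $G_i$ and the law of the overlap array determine each other, since the $G_i$ are its clusters of positive overlap. In particular $\lambda^+\ne\lambda^-$.

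By the Poisson marking theorem, a step of $\mathsf T_\xi$ preserves this form and multiplies the intensity by a constant $c^\pm$. By quasi-stationarity of the cascade, it leaves $\lambda^\pm$ unchanged. The total mass is multiplied in law by $(c^\pm)^2$. Computing the expected change of its logarithm by Gaussian integration by parts gives
$$2\log c^\pm=-\tfrac12\int\xi\,d\zeta^\pm .$$

Now add independent copies of the two unnormalized cascades, in orthogonal subspaces, and normalize. The resulting state has the same form, with cluster law $\frac12(\lambda^++\lambda^-)$. After one step, its cluster law is $(c^+\lambda^++c^-\lambda^-)/(c^++c^-)$. So it is quasi-stationary under $\xi$ exactly when $\int\xi\,d\zeta^+=\int\xi\,d\zeta^-$.

This holds for every $\xi=ar^p$ with $p\in\mathcal Q$, and fails for some other $p$. A mixture of RPCs is quasi-stationary for all $p$, so this state is not such a mixture. ∎
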